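\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rem}[theo]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\eff}{\mathrm{eff}}
\newcommand{\om}{\omega}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\varepsilon}

\title{Asymptotic behaviour of a system of charges coupled to a Maxwell field of finite energy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider any number of rigid charges with a common radial profile $\rho$, coupled to a Maxwell field of finite energy. We prove that confined charges of one sign come to rest, and that the field splits in the energy norm into a Coulomb field and a free wave. The only spectral hypothesis is that $\hat\rho$ does not vanish at all multiples of one frequency, and we show that it is necessary. Earlier results treated a single charge, and required that $\hat\rho$ have no zeros or that the charge be small. Under a slightly stronger hypothesis, which holds for the uniformly charged ball, we also treat charges of both signs. In particular, the classical hydrogen atom collapses for all initial data below the ionization energy. For some exceptional profiles we construct a free charge that moves on a circle forever.

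The proof rests on a rigidity theorem for motions that emit no radiation.
\end{abstract}

\tableofcontents

\section{Introduction}

We study finitely many particles that exchange energy with a Hamiltonian thermostat of finite energy. The thermostat is the Maxwell field, the particles are rigid charges, and the question is whether radiation stops them.

When the coupling is linear in the positions, this question was treated by Treschev \cite{Tr} for one oscillator and then in \cite{Dym12,Sau,Dym17} for networks. Dymov \cite{Dym17} proved that a network comes to rest at a critical point of an effective potential under two main hypotheses. The thermostats must be coupled to every nonzero frequency, and the oscillators attached to them must control the others through the graph. Some hypotheses of this kind are unavoidable, since a harmonic network may have a normal mode that no thermostat sees.

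Linear coupling is the dipole approximation to the interaction of a charge with its field. For the exact interaction, the problem is the classical one of radiation damping. Komech, Spohn and Kunze \cite{KSK} proved relaxation for one confined particle in a scalar field. Komech and Spohn \cite{KS} proved it for the Maxwell field, and Imaikin, Komech and Mauser \cite{IKM} obtained convergence to uniform motion for a free charge. These works assume that the initial field decays at a prescribed rate and that the charge profile satisfies the \emph{Wiener condition}
\begin{equation}\label{wiener}
\hat\rho(k)\ne0\qquad\text{for all }k\in\R^3 .
\end{equation}
Condition \eqref{wiener} has been avoided for a small charge \cite{IKS}. See \cite{Sp,KK} for surveys.

Two obstacles remained. First, \eqref{wiener} fails whenever $\hat\rho$ changes sign, for instance for the uniformly charged ball. It cannot simply be dropped: Schott \cite{Sch} found that a uniformly charged sphere does not radiate on periodic orbits of suitable periods, and further examples are discussed in \cite{BW,Goe}. Second, the waves emitted by several charges can cancel each other. Several charges have been studied over long finite times \cite{KuS}, but we know of no theorem on their relaxation as $t\to\infty$, even under \eqref{wiener}.

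We remove both obstacles. Let $Z$ be the set of real zeros of $\hat\rho$, viewed as a function of $|k|$. For any number of charges of one sign, any confining potential and any initial data of finite energy, we prove that
\begin{equation}\label{intro}
\dot q(t)\to0,\qquad \dist\big(q(t),\{\nabla V^{\eff}=0\}\big)\to0\qquad\text{as }t\to\infty,
\end{equation}
provided that $Z$ contains no set $\{\la,2\la,3\la,\dots\}$. This condition is also necessary. Thus one thermostat suffices for any number of particles, with no assumption on the graph of interactions or on the size of the charges. We also prove that, without external forces, a bound cluster tends to uniform translation. The collapse of the classical hydrogen atom is a corollary.

The main new step is to show that a bounded motion is non-radiating only if \emph{every} observable $\sum_je_jf(q_j(t))$ has its spectrum in $Z\cup\{0\}$. Taking for $f$ the indicator of a half-space leads to an arithmetic problem of the kind met in tilings of the line. We solve it with Cohen's idempotent theorem, following Meyer \cite{Me} and Kolountzakis and Lagarias \cite{KL}.

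Several other ideas are borrowed. The passage to limit trajectories is due to Komech, see \cite{KK}, and our test waves come from Lax--Phillips theory \cite{LP}. That the field of a non-radiating source vanishes outside a ball is classical \cite{DW}. The power sums in Lemma~\ref{lem:point} are familiar from the converse of Abel's theorem \cite{Gr}. Strong convergence of the field is obtained by pairing the past and future Duhamel formulas, as in \cite{Tao}.

Section~\ref{sec:setup} contains the model, the results and an outline of the argument. Section~\ref{sec:prel} develops the tools, and Section~\ref{sec:proofs} proves the convergence theorems. Section~\ref{sec:periodic} constructs periodic solutions for the exceptional profiles.

\section{Setup and results}\label{sec:setup}

\subsection{Setup}

We work with the Abraham model \cite{Sp}, with the speed of light equal to one. The particles $j=1,\dots,N$ have masses $m_j$, charges $e_j$, positions $q_j\in\R^3$ and momenta $p_j\in\R^3$. The equations are
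\begin{gather}
\dot E=\curl B-J,\quad \dot B=-\curl E,\quad \dv E=\sum_je_j\rho(x-q_j),\quad\dv B=0,\label{maxwell}\\
\dot q_j=\frac{p_j}{\sqrt{m_j^2+|p_j|^2}},\qquad
\dot p_j=-\nabla_{q_j}V(q)+e_j\int\rho(x-q_j)\,(E+\dot q_j\times B)\,dx,\label{newton}
\end{gather}
where $J=\sum_je_j\dot q_j\,\rho(x-q_j)$. The potential $V$ contains all external forces and all mechanical interactions.

Write $F=(E,B)$. Let $F_\perp$ be the transverse (divergence-free) part of $F$, and let $U(t)$ be the unitary group of the free Maxwell equations in $L^2=L^2(\R^3;\R^6)$. The norm and scalar product of $L^2$ are $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$. In Fourier variables $F_\perp$ is a continuum of harmonic oscillators of frequency $|k|$, as in \cite{Dym17}. The coupling now depends on $q_j$ through $\hat\rho(k)e^{-ik\cdot q_j}$.

A \emph{solution} has $(q,p)\in C^1$ and $F\in C(\R;L^2)$. It conserves the energy
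\[
\mathcal H=\sum_j\sqrt{m_j^2+|p_j|^2}+V(q)+\tfrac12\|F\|^2 .
\]
Under assumption A1 below, a global solution exists for all finite-energy data obeying the constraints in \eqref{maxwell}: one expresses $F$ through $q$ by Duhamel's formula and applies Schauder's theorem. It is unique if $\rho\in H^1$ and $V\in C^2$, cf.~\cite{KS,BD}. We do not use uniqueness. Conservation of energy bounds $\|F\|$ and gives $\sup_{j,t}|\dot q_j|<1$.

For $|v|<1$ let $\varphi_v$ be the decaying solution of $(-\Delta+(v\cdot\nabla)^2)\varphi_v=\rho$, and put
\[
\Phi_v=\big(-\nabla\varphi_v+v\,(v\cdot\nabla\varphi_v),\ -v\times\nabla\varphi_v\big),\qquad W_v=\rho*\varphi_v .
\]
Then $\Phi_v(x-vt)$ is the field of a unit charge in uniform motion. The force it exerts on a unit charge with the same velocity and relative position $x$ is $-(1-|v|^2)\nabla W_v(x)$. The \emph{effective potential} is
\[
V^{\eff}(q)=V(q)+\frac12\sum_{i,j}e_ie_jW_0(q_i-q_j).
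\]

\subsection{Assumptions}

\begin{description}
\item[A1] \emph{The profile $\rho\in L^2(\R^3)$ is real, radial and compactly supported, and $\int\rho=1$. We have $m_j>0$ and $e_j\neq0$. The potential $V\in C^1(\R^{3N})$ is bounded below.}
\end{description}
Put $\rho_1(s)=\int_{\R^2}\rho(s,y)\,dy$. This function is even and $\hat\rho(k)=\hat\rho_1(|k|)$. Set
\[
Z=\{\la\in\R:\ \hat\rho_1(\la)=0\}.
\]
\begin{description}
\item[A2] \emph{One of the following holds.}

(a) \emph{All $e_j$ have the same sign, and $Z$ contains no set $\la\N=\{\la,2\la,\dots\}$ with $\la>0$.}

(b) \emph{The set $Z$ contains no infinite arithmetic progression.}
\item[A3] \emph{No nonempty subset of the particles has total charge zero.}
\end{description}

The Wiener condition says that $Z=\emptyset$, so it implies A2(b). The uniform ball of radius one also satisfies A2(b). Indeed, its zeros solve $\sin\la=\la\cos\la$. Along a progression $a+bn$ of solutions the cosine would tend to zero. This forces $\sin b=0$, and then the cosine vanishes along the progression, which is impossible.

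Assumption A3 is automatic for charges of one sign. It cannot be omitted in Theorem~\ref{th:conf}: two opposite charges of equal mass, placed at the same point of the same potential well, oscillate together without creating any field.

\subsection{Main results}

We state the results for $t\to+\infty$. Time reversal gives the same results for $t\to-\infty$.

\begin{theo}\label{th:conf}
Assume \emph{A1--A3}. Consider a solution for which $q(t)$, $t\ge0$, is bounded; this holds for every solution if $V(q)\to\infty$ as $|q|\to\infty$. Then \eqref{intro} holds, $\ddot q(t)\to0$, and there is a transverse field $F_+\in L^2$ such that
\begin{equation}\label{res1}
\Big\|F(t)-\sum_je_j\Phi_0(\cdot-q_j(t))-U(t)F_+\Big\|\to0 .
\end{equation}
If the critical points of $V^{\eff}$ are isolated, then $q(t)$ converges to one of them.
\end{theo}

Next we remove the external forces. Neutral clusters are now allowed.

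\begin{theo}\label{th:free}
Assume \emph{A1}, \emph{A2} and $V=0$. Consider a solution for which all distances $|q_i(t)-q_j(t)|$, $t\geq0$, are bounded, and put $v(t)=\dot q_1(t)$. Then for every $j$
\begin{equation}\label{res2}
\ddot q_j(t)\to0,\qquad \dot q_j(t)-v(t)\to0,\qquad \sum_ie_i\nabla W_{v(t)}\big(q_j(t)-q_i(t)\big)\to0,
\end{equation}
and there is a transverse field $F_+\in L^2$ such that
\begin{equation}\label{res3}
\Big\|F(t)-\sum_je_j\Phi_{v(t)}(\cdot-q_j(t))-U(t)F_+\Big\|\to0 .
\end{equation}
For $N=1$ this applies to every solution, and $v(t)$ converges.
\end{theo}

\begin{cor}[Collapse of the hydrogen atom]\label{cor:atom}
Assume \emph{A1} and \emph{A2(b)}, with $\rho$ radially nonincreasing. Let $N=2$, $V=0$ and $e_1=-e_2=e$. If
\[
\mathcal H<m_1+m_2+e^2W_0(0),
\]
then $q_1(t)-q_2(t)\to0$, the two velocities converge to a common limit, and $\|F(t)-U(t)F_+\|\to0$.
\end{cor}

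The threshold here is the energy of the two particles at rest and infinitely far apart. The next theorem shows that, for charges of one sign, A2(a) is necessary and sufficient for relaxation in all confining potentials.

\begin{theo}\label{th:sharp}
\begin{enumerate}
\item Let $\rho,m_j,e_j$ be as in \emph{A1}, and suppose that $\la\N\subset Z$ for some $\la>0$. Then there are a smooth potential $V$ tending to infinity and a time-periodic solution in which all the particles move with constant nonzero speed.
\item There is a smooth profile $\rho\geq0$ satisfying \emph{A1} such that, for $N=1$, $V=0$, any charge $e\ne0$ and a suitable mass, there is a solution in which the particle moves uniformly on a circle.
\end{enumerate}
\end{theo}

The second item gives, in the full nonlinear model, the self-oscillations that Bohm and Weinstein \cite{BW} found in a linear approximation.

The convergence results follow from a purely kinematic statement.

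\begin{defi}
A \emph{motion} is a collection of $C^1$ curves $q_1,\dots,q_N:\R\to\R^3$ with
\[
v_*:=\sup_{j,t}|\dot q_j(t)|<1,\qquad d:=\sup_{i,j,t}|q_i(t)-q_j(t)|<\infty .
\]
For $\om\in S^2$ let $\tau_j$ be the inverse of the function $t\mapsto t-\om\cdot q_j(t)$, and define the bounded function
\[
y_\om(\theta)=\om\times\frac{d}{d\theta}\sum_je_j\,q_j(\tau_j(\theta)).
\]
The motion is \emph{non-radiating} if $\rho_1*y_\om$ is constant for every $\om\in S^2$.
\end{defi}

Up to a constant factor, $(\rho_1*y_\om)'$ is the amplitude of the magnetic field emitted in the direction $\om$.

\begin{theo}\label{th:rigid}
Assume \emph{A1} and \emph{A2}. For every non-radiating motion there is a vector $v$, $|v|<1$, such that
\begin{equation}\label{rigid}
\sum_je_j\,(\dot q_j(t)-v)\,\delta_{q_j(t)}=0\qquad\text{for all }t\in\R .
\end{equation}
\end{theo}

\begin{rem}
The bound on the distances is needed here. Take two equal charges on one axis, at $x=\pm\sqrt{1+a^2t^2}$ with $0<a<1$. The sum of the two roots of $x^2=1+a^2(\theta+cx)^2$ is linear in $\theta$, so $y_\om$ is constant although the charges accelerate. We do not treat solutions in which the distances are unbounded. Nor do we claim that A2(b) is optimal for charges of both signs.
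\end{rem}

\subsection{Outline of the proof}

Since the energy is finite, every limit of time shifts of a solution is a non-radiating motion. Hence $y_\om$ has its spectrum in the discrete set $Z\cup\{0\}$.

If this motion is unbounded, the Doppler effect excludes the nonzero frequencies and $y_\om$ is constant. Differentiating in $\om$ along a complex null direction then shows that all power sums of the transverse positions are polynomials in $\theta$. This forces uniform translation.

If the motion is bounded, we convolve the current of the corresponding point charges in time with $\rho_1$. The resulting source produces no oscillating field far away. At each time it is supported on finitely many arcs, and arcs do not separate $\R^3$. By unique continuation its oscillating part vanishes. It follows that the charge in a half-space is a step function of time with spectrum in $Z\cup\{0\}$. The jumps of such a function lie on arithmetic progressions, and this produces a progression in $Z$ unless the charges are at rest.

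\section{Preliminary results}\label{sec:prel}

Assumption A1 is in force throughout.

\subsection{Step functions with sparse spectrum}

The spectrum of a bounded function $u$ is the support of $\hat u(\la)=\int e^{-i\la t}u(t)\,dt$. The function $\hat\rho_1$ is entire of exponential type and $\hat\rho_1(0)=1$. So $Z$ is locally finite and, by Jensen's formula,
\begin{equation}\label{count}
\#\big(Z\cap[-\Lambda,\Lambda]\big)=O(\Lambda).
\end{equation}
If $u$ is bounded and $\rho_1*u$ is constant, the spectrum of $u$ lies in $Z_0:=Z\cup\{0\}$. A bounded function whose spectrum is one point is an exponential. Hence
\begin{equation}\label{bohr}
\hat u=2\pi\sum_{\la\in Z_0}b_\la\delta_\la,\qquad b_\la=\lim_{T\to\infty}\frac1{2T}\int_{-T}^Tu(t)e^{-i\la t}\,dt .
\end{equation}
Moreover $b_\la e^{i\la t}=\chi*u$ whenever $\hat\chi\in C_c^\infty$ equals one near $\la$ and its support meets $Z_0$ only at $\la$.

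We shall use three classical theorems.

\begin{description}
\item[T1] (Cohen \cite{Co}, Rosenthal \cite{Ro}; see also \cite{KL}.) \emph{Suppose that the indicator of a locally finite set $S\subset\R$ is the Fourier transform of a finite measure on the Bohr compactification of $\R$. Then $S$ differs by a finite set from a finite union of two-sided arithmetic progressions.}
\item[T2] (Skolem, Mahler, Lech \cite{Le}.) \emph{Let $a_n=\sum_{l=1}^Lc_lz_l^n$, $n\in\mathbb Z$, with complex $c_l$ and $z_l\neq0$. There is $M\ge1$ such that, in each residue class modulo $M$, either all $a_n$ vanish or only finitely many $a_n$ with $n\ge0$ vanish.}
\item[T3] (Holmgren; \cite[Theorem 8.6.8]{Ho}.) \emph{Let $X_1\subset X_2\subset\R^4$ be open convex sets. Suppose that every hyperplane $\{t-\om\cdot x=c\}$, $\om\in S^2$, which meets $X_2$ also meets $X_1$. Then a distribution that solves the wave equation in $X_2$ and vanishes in $X_1$ vanishes in $X_2$.}
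\end{description}

\begin{lem}\label{lem:step}
Let $u$ be a step function taking finitely many values, with $\rho_1*u$ constant. Suppose that the number $n(T)$ of its jumps in $[-T,T]$ is finite for all $T$, and that $\liminf_{T\to\infty}n(T)/T<\infty$.
\begin{enumerate}
\item If $Z$ contains no infinite arithmetic progression, then $u$ is constant almost everywhere.
\item If $Z$ contains no set $\la\N$, then the mean $b_0$ is a rational linear combination of the values of $u$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $\nu=u'$ and $\phi(s)=\nu(\{s\})$. Integrating by parts in \eqref{bohr}, along a sequence with $n(T)=O(T)$, we get $|\la b_\la|\le C$ for all $\la$. Take $g\in C_c^\infty(\R)$ with $g(0)=1$. Then
\[
\phi(s)=\lim_{\eps\to0}\int g\Big(\frac{t-s}\eps\Big)\,\nu(dt)=\lim_{\eps\to0}\sum_{\la\in Z}i\la b_\la\,\eps\,\hat g(-\eps\la)\,e^{i\la s}.
\]
By \eqref{count}, the sum of the moduli of the coefficients is bounded uniformly in $\eps\le1$. By weak compactness, $\phi$ is the Fourier transform of a finite measure on the Bohr compactification. Since $\phi$ takes finitely many values, the indicator of each of its level sets is a polynomial in $\phi$, and is again such a transform. So T1 applies to every nonzero level set.

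Group the resulting progressions according to commensurability of their differences. Two progressions from different groups share at most one point. Therefore
\[
\nu=\nu_0+\nu_1+\dots+\nu_I,
\]
where $\nu_0$ has finite support, and the $\nu_i$ with $i\ge1$ are periodic measures with locally finite support and pairwise incommensurable periods $T_i$. The Fourier transform of $\nu_0=\nu-\sum_{i\geq 1}\nu_i$ is both a continuous function and a pure point measure, so $\nu_0=0$.

Fix $i\geq1$ and let $a_n$ be the Fourier coefficient of $\nu_i$ at the frequency $2\pi n/T_i$. For $n\ne0$ this frequency occurs in no other summand. Hence $a_n\neq0$ implies $2\pi n/T_i\in Z$. The sequence $a_n$ has the form required in T2; let $M_i$ be the corresponding modulus.

In case 1, $a_n$ must vanish on every residue class. So all $\nu_i$ vanish, and $u$ is constant.

In case 2, $a_n$ must vanish on the class of $0$, since otherwise $Z$ would contain $(2\pi M/T_i)\N$ for a large multiple $M$ of $M_i$. Let $\mathcal A_i$ be the operator of averaging over the shifts by $lT_i/M_i$, $0\le l<M_i$. Then $\mathcal A_i\nu_i=0$. These operators commute, so $\mathcal A_1\cdots\mathcal A_Iu$ has zero derivative. It therefore equals its mean $b_0$ almost everywhere. Its values are rational combinations of the values of $u$.
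\end{proof}

\subsection{Limit trajectories}

Fix a solution as in Theorem~\ref{th:conf} or Theorem~\ref{th:free}, and a sequence $t_n\to\infty$. Put $x_n=0$ in the first case and $x_n=q_1(t_n)$ in the second.

The momenta and their derivatives are bounded for $t\ge0$. After passing to a subsequence, $q_j(t_n+t)-x_n\to\bar q_j(t)$ in $C^1_{\rm loc}(\R)$, and $F(t_n,\cdot+x_n)$ converges weakly in $L^2$. The shifted currents converge in $L^2$, locally uniformly in $t$. By Duhamel's formula, $F(t_n+t,\cdot+x_n)\rightharpoonup\bar F(t)$ for every $t$. The forces then converge pointwise and boundedly. Thus $(\bar q,\bar F)$ solves \eqref{maxwell}--\eqref{newton} on $\R$, the norm $\|\bar F(t)\|$ is bounded, and $\ddot q_j(t_n)\to\ddot{\bar q}_j(0)$. We call $(\bar q,\bar F)$ a \emph{limit trajectory} and denote its current by $\bar J$.

For a motion $q$, a function $K\in C_c^\infty(\R)$ and $\om\in\R^3$ with $|\om|<1/v_*$, define
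\[
Y_K(\om)=\sum_je_j\int K\big(t-\om\cdot q_j(t)\big)\,\dot q_j(t)\,dt .
\]
This is a smooth function of $\om$. A change of variable gives
\begin{equation}\label{Y}
\om\times Y_K(\om)=\int K(\theta)\,y_\om(\theta)\,d\theta,\qquad\om\in S^2 .
\end{equation}

\begin{prop}\label{prop:limit}
The fields $U(-t)F_\perp(t)$ converge weakly to some $F_+$ as $t\to\infty$. For every limit trajectory:
\begin{enumerate}
\item the motion $\bar q$ is non-radiating;
\item $\big(F(t_n)-U(t_n)F_+\big)(\cdot+x_n)\to\bar F(0)$ strongly in $L^2$;
\item if $\bar q$ satisfies \eqref{rigid}, then $\bar F(t)=\sum_je_j\Phi_v(\cdot-\bar q_j(t))$.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Step 1.} Call $\eta=(\eta_E,\eta_B)$ a \emph{test wave} if $\eta(t)=U(t)\eta(0)$, the field $\eta(0)\in L^2$ is transverse, and $\eta(t,x)=0$ for $|t|>|x|+C$ with some $C$. We need two families of test waves.

(a) If $f\in L^2$ is supported in $\{|x|\le C\}$, then $U(t)f_\perp$ is a test wave with the same $C$. Indeed, it is obtained from $f$ by applying derivatives and the operators $|D|^{-1}\sin t|D|$ and $|D|^{-2}\cos t|D|$, where $|D|=\sqrt{-\Delta}$. Their kernels are $\pm\delta(|x|-|t|)/(4\pi|x|)$ and $\mathbf 1_{\{|x|>|t|\}}/(4\pi|x|)$. The fields $f_\perp$ are dense among transverse fields.

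(b) If $b$ is a smooth tangent vector field on $S^2$ and $h\in C_c^\infty(\R)$, then
\[
\eta(t,x)=\int_{S^2}\big(b(\om),\ \om\times b(\om)\big)\,h'(t-\om\cdot x)\,d\om
\]
is a test wave. It lies in $L^2$ because its Fourier transform is $O(|k|^{-1}(1+|k|)^{-2})$.

For every test wave, $\frac d{dt}\langle F(t),\eta(t)\rangle=-\langle J(t),\eta_E(t)\rangle$. The right-hand side vanishes for large $t$, since the speeds are bounded away from one. Together with the bound on $\|F\|$, this gives the weak limit $F_+$. Put $G(t)=F_\perp(t)-U(t)F_+$. Then
\begin{equation}\label{two}
\langle G(t),\eta(t)\rangle=\int_t^\infty\langle J,\eta_E\rangle\,ds
=\langle F(0)-F_+,\eta(0)\rangle-\int_0^t\langle J,\eta_E\rangle\,ds .
\end{equation}

\emph{Step 2.} Apply \eqref{two} at time $t_n+t$ to the test wave $\eta_n(s,x)=\eta(s-t_n,x-x_n)$. The field $\eta_n(0)$ has fixed norm and vanishes on a ball of radius $t_n-|x_n|-C\to\infty$, so $\eta_n(0)\rightharpoonup0$. The integrands vanish unless $|s-t_n|$ is less than a constant independent of $n$. In the limit we get
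\begin{equation}\label{twobar}
\langle\bar F(t),\eta(t)\rangle=\int_t^\infty\langle\bar J,\eta_E\rangle\,ds=-\int_{-\infty}^t\langle\bar J,\eta_E\rangle\,ds .
\end{equation}
We also get $G(t_n)(\cdot+x_n)\rightharpoonup\bar F_\perp(0)$.

By \eqref{twobar}, $\int_\R\langle\bar J,\eta_E\rangle\,ds=0$. For the waves (b) this reads
\[
\int_{S^2}b(\om)\cdot Y_{\rho_1*h'}(\om)\,d\om=0,
\]
where $Y$ is computed for $\bar q$. Since $b$ and $h$ are arbitrary and $\rho_1$ is even, \eqref{Y} gives item 1.

\emph{Step 3.} Put $Q(t,T)=-\int_{t-T}^tU(t-s)(J(s),0)_\perp\,ds$. By Duhamel's formula,
\[
G(t)=U(t)(F_\perp(0)-F_+)+Q(t,t).
\]
The scalar product of the first term with $G(t)$ tends to zero, by the definition of $F_+$.

For fixed $s<t$, apply the first equality in \eqref{two} to $\eta(s')=U(s'-s)(J(s),0)_\perp$. By (a) and the bounds on the speeds and distances, $\langle J(s'),\eta_E(s')\rangle=0$ for $s'-s>T_0$, where $T_0$ does not depend on $s$. So $\langle G(t),\eta(t)\rangle=0$ if $s<t-T_0$. Hence, for every fixed $T\ge T_0$,
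\[
\|G(t)\|^2=\langle Q(t,T),G(t)\rangle+o(1).
\]
The fields $Q(t_n,T)(\cdot+x_n)$ converge strongly to $\bar F_\perp(0)-U(T)\bar F_\perp(-T)$. Therefore
\[
\lim_n\|G(t_n)\|^2=\big\langle\bar F_\perp(0)-U(T)\bar F_\perp(-T),\ \bar F_\perp(0)\big\rangle .
\]
By \eqref{twobar}, $U(T)\bar F_\perp(-T)\rightharpoonup0$ as $T\to\infty$. So the limit equals $\|\bar F_\perp(0)\|^2$, and the weak convergence of $G(t_n)(\cdot+x_n)$ is strong. The longitudinal part of $F$ is $\sum_je_j\Phi_0(\cdot-q_j)$, which depends continuously on $q$. This proves item 2.

\emph{Step 4.} If \eqref{rigid} holds, the continuity equation shows that the measure $\sum_je_j\delta_{\bar q_j(t)}$ is translated with velocity $v$. So $F^v(t)=\sum_je_j\Phi_v(\cdot-\bar q_j(t))$ equals $F^v(0,\cdot-vt)$ and solves \eqref{maxwell} with the same sources as $\bar F$. Thus $\langle\bar F(t)-F^v(t),\eta(t)\rangle$ is independent of $t$ for each test wave. As $t\to-\infty$, the term with $\bar F$ vanishes by \eqref{twobar}. The term with $F^v$ tends to zero because $\eta(t,\cdot+vt)\rightharpoonup0$. Since $\bar F-F^v$ is transverse, it is zero.
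\end{proof}

\subsection{Main lemmas}

In this subsection $q$ is a non-radiating motion. Call a time $t_0$ \emph{regular} if, for each pair $i,j$, either $q_i(t_0)\ne q_j(t_0)$ or $q_i=q_j$ near $t_0$. The other times form a finite union of boundaries of closed sets, so regular times form an open dense set. Near a regular time the particles split into \emph{groups}: members of one group coincide, and different groups are apart. A group is \emph{charged} if its total charge is nonzero. By continuity, \eqref{rigid} is equivalent to the statement that every charged group has velocity $v$ at every regular time.

\begin{lem}\label{lem:doppler}
If the motion is unbounded, then $y_\om$ is constant for every $\om$.
\end{lem}

\begin{proof}
Fix $\la\in Z$ and choose $\chi$ as after \eqref{bohr}, so that $(\chi*y_\om)(\theta)=c(\om)e^{i\la\theta}$. Taking $\theta=t-\om\cdot q_1(t)$ gives
\[
c(\om)\,e^{i\la(t-\om\cdot q_1(t))}=\om\times\sum_je_j\int\chi\big(t-s-\om\cdot(q_1(t)-q_j(s))\big)\,\dot q_j(s)\,ds .
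\]
The function $\chi$ is in the Schwartz class and $|q_1(t)-q_j(s)|\le v_*|t-s|+d$. So the right-hand side is bounded in $C^1(S^2)$, uniformly in $t$. In particular $c\in C^1(S^2)$.

Differentiate the left-hand side in $\om$. If $c(\om)\ne0$, we find that the component of $q_1(t)$ orthogonal to $\om$ is bounded in $t$. If $c\not\equiv0$, this holds for an open set of directions, and the motion is bounded. Hence $c\equiv0$ for every $\la\in Z$, and the spectrum of $y_\om$ lies in $\{0\}$.
\end{proof}

\begin{lem}\label{lem:point}
If $y_\om$ is constant for every $\om$, then \eqref{rigid} holds for some $v$.
\end{lem}

\begin{proof}
\emph{Step 1.} Fix $\om_0\in S^2$. Complete it to an orthonormal basis $n_1,n_2,\om_0$, and put $n=n_1+in_2$. For the complex bilinear product we have $n\cdot n=n\cdot\om_0=0$ and $n\times\om_0=\pm in$. With $\tau_j$ taken for the direction $\om_0$, define
\[
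w_j(\theta)=n\cdot q_j(\tau_j(\theta)),\qquad P_m(\theta)=\sum_je_j\,w_j(\theta)^m\quad(m\ge0).
\]
We claim that every $P_m$ is a polynomial.

Let $h\in C_c^\infty(\R)$. By \eqref{Y}, the smooth function $X(\om)=(n\times\om)\cdot Y_{h'}(\om)$ vanishes on $S^2$. So near $S^2$ it is a smooth multiple of $|\om|^2-1$. Every power of the operator $n\cdot\nabla_\om$, applied to $|\om|^2-1$, gives zero at $\om_0$. Hence $(n\cdot\nabla_\om)^mX(\om_0)=0$ for all $m\geq0$. Since $(n\cdot\nabla_\om)(n\times\om)=0$, this means that
\[
\sum_je_j\int h^{(m+1)}\big(t-\om_0\cdot q_j\big)\,(n\cdot q_j)^m\,(n\cdot\dot q_j)\,dt=0 .
\]
Thus $\int h^{(m+1)}P_{m+1}'\,d\theta=0$ for all $h$, and the claim follows.

\emph{Step 2.} Let $\mu_\theta=\sum_je_j\delta_{w_j(\theta)}$, a signed measure on $\mathbb C$. We show that $\mu_\theta$ is the translate of $\mu_0$ by $u\theta$, for some $u\in\mathbb C$. We may assume that the largest number $r$ of atoms of $\mu_\theta$, $\theta\in\R$, is positive. Note that $w_j=O(1+|\theta|)$. The differences $w_i-w_j$ are bounded, because $|\tau_i-\tau_j|\le d/(1-v_*)$.

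Consider the polynomial $H=\det(P_{a+b})_{0\le a,b<r}$. If $\mu_\theta$ has $r$ atoms $z_a$ with weights $c_a$, then
\[
H(\theta)=\prod_ac_a\prod_{a<b}(z_a-z_b)^2\neq0 .
\]
If it has fewer atoms, then $H(\theta)=0$. So $H$ is bounded, hence a nonzero constant, and there are always exactly $r$ atoms.

Replacing the last column $(P_{a+r-1})_a$ by $(P_{a+r})_a$ multiplies the determinant by $\sum_az_a$. Hence $\sum_az_a$ is a polynomial in $\theta$ of at most linear growth. It follows that all $w_j(\theta)-u\theta$ are bounded, for some $u$. The sums $\sum_je_j(w_j-u\theta)^m$ are then bounded polynomials, so they are constant. These sums determine a measure of finite support, by Lagrange interpolation. This proves the assertion.

\emph{Step 3.} Consider a charged group at a regular time $t_0$, with position $x_0$ and velocity $v_0$. Let $w(\theta)$ be the common value of $w_j(\theta)$ for its members, for $\theta$ near $\theta_0=t_0-\om_0\cdot x_0$.

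Suppose that $w_j(\theta_0)=w(\theta_0)$ for a particle $j$ outside the group. Then the light ray through $(t_0,x_0)$ with direction $\om_0$ meets the world line of $j$. That world line meets the light cone of $(t_0,x_0)$ in only two points, both different from the vertex. So this happens for only finitely many $\om_0$.

For all other $\om_0$, the point $w(\theta)$ is an atom of $\mu_\theta$ when $\theta$ is near $\theta_0$. By Step 2 the continuous function $w(\theta)-u\theta$ takes finitely many values there, so it is locally constant. This gives
\[
\frac{n\cdot v_0}{1-\om_0\cdot v_0}=u .
\]
The right-hand side depends on neither the group nor the time. Let $v_1$ be the velocity of any other charged group at any regular time. Then $v_0/(1-\om\cdot v_0)$ and $v_1/(1-\om\cdot v_1)$ have the same component orthogonal to $\om$, for all but finitely many $\om$, and hence for all $\om$. Taking $\om$ parallel to $v_0$ and then orthogonal to $v_0$, we obtain $v_1=v_0$.
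\end{proof}

\begin{lem}\label{lem:local}
If the motion is bounded, then for every smooth $f:\R^3\to\R$ the function $\rho_1*\sum_je_jf(q_j(\cdot))$ is constant.
\end{lem}

\begin{proof}
Let $|q_j(t)|\le L$ for all $j$ and $t$. Take $h\in C_c^\infty(\R)$, put $K=\rho_1*h'$, and define
\[
S(t)=\sum_je_j\int K(t-s)\,\dot q_j(s)\,\delta_{q_j(s)}\,ds,\qquad
A(t,x)=\sum_je_j\int\frac{K(t-s-|x-q_j(s)|)}{4\pi|x-q_j(s)|}\,\dot q_j(s)\,ds .
\]
For each $t$, $S(t)$ is a vector measure supported on finitely many compact arcs. We have $\Box A=S$, where $\Box=\partial_t^2-\Delta$. The field $\beta=\curl A$ is locally integrable in $\R^4$, since $|x|^{-2}$ is locally integrable in $\R^3$.

\emph{Step 1: $\beta=0$ for $|x|>2L$.} Let $\hat\chi\in C_c^\infty(\R\setminus\{0\})$. Convolving $A$ in time with $\chi$ replaces $K$ by $\chi*K$, which is entire and decreases rapidly in every horizontal strip. Write $x=r\om$, $\theta=t-r$ and $\eps=1/r$. For $|y|\le L$,
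\[
|x-y|-r=\eps^{-1}\Big(\sqrt{1-2\eps\,\om\cdot y+\eps^2|y|^2}-1\Big)
\]
is analytic and bounded in the complex disc $|\eps|\le1/(2L)$. Hence, for $r>2L$, we have a convergent expansion
\[
\chi*\beta=\sum_{m\ge1}r^{-m}\beta_m(\theta,\om),
\]
which may be differentiated term by term. The coefficients are bounded in $\theta$ and have no spectrum at zero. The first one is
\[
\beta_1=-\frac1{4\pi}\,\partial_\theta(\chi*K*y_\om)=0,
\]
because the motion is non-radiating. The equation $\Box(\chi*\beta)=0$ gives
\[
2m\,\partial_\theta\beta_{m+1}=-\big(m(m-1)+\Delta_{S^2}\big)\beta_m .
\]
So $\beta_m=0$ makes $\beta_{m+1}$ independent of $\theta$, and hence zero. By induction $\chi*\beta=0$ for $r>2L$. As $\chi$ is arbitrary, $\beta(\cdot,x)$ is constant for $|x|>2L$. It is also the time derivative of a bounded function, because $K=(\rho_1*h)'$. Hence it vanishes.

\emph{Step 2: $\beta=0$ almost everywhere.} Take $(t_0,x_0)$ with $x_0$ on none of the curves $q_j(\R)$. Almost every point of $\R^4$ is of this kind. The directions from $x_0$ to points of the curves form a countable union of Lipschitz arcs in $S^2$, which has measure zero. So some ray from $x_0$ misses all the curves. Choose $x_1$ on this ray with $|x_1|>2L+1$, and put $\ell=|x_1-x_0|$. For $0<\eps<1/2$ let
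\[
X_1=\{|t-t_0|<\ell+1,\ |x-x_1|<\eps\},
\]
and let $X_2$ be the convex hull of $X_1$ and $\{|t-t_0|<\eps,\ |x-x_0|<\eps\}$.

Since $K$ has compact support, only compact arcs contribute to $S(t)$ for $|t-t_0|\le\ell+1$. These arcs are at a positive distance from the segment $[x_0,x_1]$. So for small $\eps$ we have $S=0$ and $\Box\beta=0$ in $X_2$. By Step 1, $\beta=0$ in $X_1$. Each function $t-\om\cdot x$ has the same range on $X_2$ as on $X_1$. By T3, $\beta$ vanishes near $(t_0,x_0)$.

\emph{Step 3.} Since $\beta$ is locally integrable, it vanishes as a distribution. Hence $\curl S(t)=0$ for every $t$, and $S(t)=\nabla g$ with $g\in L^1_{\rm loc}(\R^3)$. The function $g$ is locally constant outside the arcs that support $S(t)$. Their complement has full measure, and it is connected by the argument with rays. So $g$ is constant and $S(t)=0$.

Pairing $S(t)$ with $\nabla f$ gives $\rho_1*h'*\frac d{dt}\sum_je_jf(q_j)=0$ for all $h$. Thus $\rho_1*\sum_je_jf(q_j)$ is an affine function of $t$. It is bounded, so it is constant.
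\end{proof}

\section{Proofs of main results}\label{sec:proofs}

\subsection{Proof of Theorem \ref{th:rigid}}

For an unbounded motion the theorem follows from Lemmas~\ref{lem:doppler} and~\ref{lem:point}. Assume that the motion is bounded.

\emph{Step 1.} Fix a unit vector $\xi$ and let
\[
u_c(t)=\sum_je_j\,\mathbf 1_{\{\xi\cdot q_j(t)>c\}},\qquad c\in\R .
\]
The indicator of an open half-space is a bounded pointwise limit of smooth functions. So $\rho_1*u_c$ is constant, by Lemma~\ref{lem:local}.

Let $n(c,T)$ be the number of pairs $(j,t)$ with $|t|\le T$ and $\xi\cdot q_j(t)=c$. The area formula gives $\int n(c,T)\,dc\le2NT$. By Fatou's lemma, $u_c$ satisfies the hypotheses of Lemma~\ref{lem:step} for almost every $c$.

\emph{Step 2.} Suppose that A2(b) holds. Then $u_c$ is constant for almost every $c$. Integrating in $c$, we see that the projection of the measure $\sum_je_j\delta_{q_j(t)}$ on the direction $\xi$ does not depend on $t$. Since $\xi$ is arbitrary, the measure itself does not depend on $t$. Near a regular time each charged group sits at one of its finitely many atoms, and is therefore at rest. This is \eqref{rigid} with $v=0$.

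\emph{Step 3.} Suppose that A2(a) holds, say with $e_j>0$. Assume that some $\xi\cdot q_j$ is not constant, and let $I$ be the interior of its range. Let $b_0(c)$ be the mean of $u_c$.

For $c<c'$ in $I$, the function $u_c-u_{c'}$ is nonnegative, and it is positive on a time interval. Its coefficients in \eqref{bohr} are bounded in modulus by its mean, and they do not all vanish. Hence $b_0(c)>b_0(c')$. So $b_0$ is injective on $I$.

On the other hand, by Lemma~\ref{lem:step}(2), for almost every $c$ the number $b_0(c)$ lies in the countable set $\mathbb Qe_1+\dots+\mathbb Qe_N$. This is a contradiction. So all particles are at rest. \qed

\subsection{Proof of Theorem \ref{th:conf}}

Consider any limit trajectory. By Proposition~\ref{prop:limit}(1) and Theorem~\ref{th:rigid} it satisfies \eqref{rigid}. By A3 every group is charged, so $\dot{\bar q}_j=v$ at all regular times, and hence at all times. The motion is bounded, so $v=0$. Proposition~\ref{prop:limit}(3) gives $\bar F=\sum_je_j\Phi_0(\cdot-\bar q_j)$, and then \eqref{newton} becomes $\nabla V^{\eff}(\bar q)=0$.

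Every sequence $t_n\to\infty$ has a subsequence that defines a limit trajectory. This proves \eqref{intro} and $\ddot q\to0$, while \eqref{res1} follows from Proposition~\ref{prop:limit}(2). The set of limit points of $q(t)$ is connected, which gives the last assertion. \qed

\begin{rem}
The theorem extends to networks in which only the particles of a set $\Lambda$ are charged, with A2 and A3 imposed on $\Lambda$. Let $V$ be a sum of $C^2$ pinning potentials and of $C^2$ pair potentials $V_{ij}(q_i-q_j)$ on the edges of a graph. Assume that the Hessians $V_{ij}''$ are everywhere invertible. On a limit trajectory the charged particles are at rest and the field is static. If a particle $j$ and all its neighbours except $i$ are at rest, differentiating the $j$-th equation gives $V_{ij}''\dot{\bar q}_i=0$. So $i$ is at rest too. This is the induction of \cite{Dym17}, and it reaches every particle under the controllability assumption made there.
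\end{rem}

\subsection{Proof of Theorem \ref{th:free}}

Again every limit trajectory satisfies \eqref{rigid}. Near a regular time, a charged group moves with constant velocity. Consider a neutral group. Its members have a common value of $\gamma\dot{\bar q}_j$, where $\gamma=(1-|\dot{\bar q}_j|^2)^{-1/2}$, and they feel the same force $\mathcal L$ per unit charge. Hence
\[
\frac d{dt}(\gamma\dot{\bar q}_j)=\frac{e_j}{m_j}\,\mathcal L
\]
is the same for all members. The group contains charges of both signs, so $\mathcal L=0$.

Thus $\ddot{\bar q}_j=0$ at regular times, and by continuity at all times. Since the distances are bounded, all particles have the same constant velocity. So \eqref{rigid} holds with this velocity, and Proposition~\ref{prop:limit}(3) identifies $\bar F$. Equation \eqref{newton} then reads $\sum_ie_i\nabla W_v(\bar q_j-\bar q_i)=0$. As in the previous proof, \eqref{res2} and \eqref{res3} follow.

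It remains to prove that $v(t)$ converges when $N=1$. For $V=0$ the total momentum $\sum_jp_j+\int E\times B\,dx$ is conserved; for $L^2$ fields this follows by mollifying \eqref{maxwell}. Insert \eqref{res3} in it. The momentum of $U(t)F_+$ is constant. The cross terms tend to zero, because $(U(t)F_+)(\cdot+q_1(t))\rightharpoonup0$. So the momentum of the particle together with its comoving field converges. A direct computation shows that it equals $M(|v|)\,v$, with
\[
M(|v|)=\frac{m_1}{\sqrt{1-|v|^2}}+\frac{e_1^2}{(2\pi)^3}\int\frac{(k_2^2+k_3^2)\,|\hat\rho(k)|^2}{(|k|^2-|v|^2k_1^2)^2}\,dk .
\]
The function $M$ is positive and increasing, so the continuous map $v\mapsto M(|v|)v$ is injective. Since $v(t)$ stays in a compact subset of the unit ball, it converges. \qed

\subsection{Proof of Corollary \ref{cor:atom}}

The longitudinal field has energy $e^2\big(W_0(0)-W_0(q_1-q_2)\big)$. Therefore
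\[
e^2\,W_0(q_1-q_2)\ge m_1+m_2+e^2W_0(0)-\mathcal H>0 .
\]
Since $W_0$ vanishes at infinity, $q_1-q_2$ is bounded and Theorem~\ref{th:free} applies. As $\nabla W_v(0)=0$, it gives $\nabla W_{v(t)}(q_1-q_2)\to0$.

We check that $\nabla W_v(x)\neq0$ for $x\ne0$. Take the first axis along $v$. Then $W_v=g*\sigma$, where
\[
g(y)=\frac1{4\pi\sqrt{y_1^2+(1-|v|^2)(y_2^2+y_3^2)}},\qquad \sigma=\rho*\rho .
\]
The function $\sigma$ is radially nonincreasing and compactly supported, and $W_v$ is even in each coordinate. Let $x_i>0$, and let $y^*$ be the reflection of $y$ in the plane $y_i=0$. Then
\[
\partial_iW_v(x)=\int_{y_i>0}\partial_ig(y)\,\big[\sigma(x-y)-\sigma(x-y^*)\big]\,dy<0,
\]
because $\partial_ig<0$ there, while the bracket is nonnegative and is positive on an open set.

Hence $q_1-q_2\to0$. The two comoving fields in \eqref{res3} then cancel in the limit, so $\|F(t)-U(t)F_+\|\to0$. By conservation of momentum, $(m_1+m_2)v/\sqrt{1-|v|^2}$ converges, and so does $v(t)$. \qed

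\section{Periodic solutions for the exceptional profiles}\label{sec:periodic}

Here we prove Theorem~\ref{th:sharp}. Suppose that $\la\N\subset Z$ and put $T=2\pi/\la$. Let all the particles follow the same path
\[
q(t)=r(\cos\la t,\sin\la t,0),\qquad 0<r\la<1,
\]
and let $e$ be their total charge. That this motion does not radiate goes back to \cite{Sch,Goe}. We have to turn it into a solution of finite energy.

\emph{Step 1: the field.} A $T$-periodic solution of \eqref{maxwell} is determined by
\begin{equation}\label{periodic}
(1-U(T))F_\perp(0)=-\int_0^TU(T-s)(J(s),0)_\perp\,ds .
\end{equation}
On transverse fields, the symbol of $U(T)$ is unitary with eigenvalues $e^{\pm i|k|T}$. The Fourier transform of the right-hand side is $O(|\hat\rho(k)|)$. So \eqref{periodic} has a unique solution in $L^2$, provided that
\begin{equation}\label{hardy}
\hat\rho(k)/\sin(|k|T/2)\in L^2(\R^3).
\end{equation}
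To check this, put $g(s)=s\hat\rho_1(s)$. This function belongs to $L^2(\R)$ and has exponential type, so $g'\in L^2(\R)$. It vanishes on $\la\mathbb Z$. Hardy's inequality on each interval $[n\la,(n+1)\la]$ gives $g(s)/\sin(sT/2)\in L^2(\R)$, which is \eqref{hardy}.

\emph{Step 2: the force.} By uniqueness, the periodic field rotates rigidly with the particles and is symmetric under reflection in the plane of the orbit. So the Lorentz force $\mathcal L(t)$ per unit charge lies in this plane and is constant in the rotating frame. The field energy is constant, so $e\,\dot q\cdot\mathcal L=0$. If $e=0$, the field vanishes. In either case $\mathcal L(t)=\ell\,q(t)$ for a real constant $\ell$.

Put $\gamma=(1-r^2\la^2)^{-1/2}$. Choose smooth radial functions $V_j$, tending to infinity, such that
\[
\nabla V_j(x)=(m_j\gamma\la^2+e_j\ell)\,x\qquad\text{for }|x|=r .
\]
Then \eqref{newton} holds with $V=\sum_jV_j(q_j)$. This proves item 1.

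\emph{Step 3: a free charge.} Let $N=1$ and let $\rho$ be smooth. By Step 2, the circle is an orbit with $V=0$ and mass $m_1=-e\ell/(\gamma\la^2)$, provided that this number is positive. We compute $\ell$ for small $r$.

Replace $J$ by $e\dot q(t)\rho(x)$. This changes the Fourier transform of the current by $O(r^2|k||\hat\rho(k)|)$. For smooth $\rho$, the proof of \eqref{hardy} also applies with an extra factor $|k|$. So $F_\perp$ changes by $O(r^2)$ in $L^2$, and $\|F_\perp\|=O(r)$. For the new current, the periodic transverse electric field is
\[
\hat E_\perp=-\,\frac{e\,\hat\rho(k)}{|k|^2-\la^2}\,\Big(\ddot q-\frac{k\,(k\cdot\ddot q)}{|k|^2}\Big).
\]
The longitudinal self-force vanishes, and the magnetic force is $O(r^2)$. Hence
\[
\ell=e\la^2\mu+O(r),\qquad \mu=\frac2{3(2\pi)^3}\int\frac{|\hat\rho(k)|^2}{|k|^2-\la^2}\,dk .
\]
It suffices to find a profile with $\la\N\subset Z$ and $\mu<0$.

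Let $\varsigma$ be the uniform probability measure on the sphere of radius $\pi/\la$. Its Fourier transform vanishes for $|k|\in\la\N$. Let $\zeta\ge0$ be a smooth, radial, compactly supported function of integral one, and put $\rho=\varsigma*\big(\eps^3\zeta(\eps\,\cdot)\big)$. The function $|\hat\varsigma(k)|^2/(|k|^2-\la^2)$ is bounded and continuous, and equals $-\la^{-2}$ at $k=0$. By dominated convergence,
\[
\eps^{-3}\mu\to-\frac2{3\la^2}\int\zeta^2\,dx<0\qquad\text{as }\eps\to0 .
\]
Choosing first $\eps$ and then $r$ small proves item 2. \qed

\end{document}
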